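\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\ev}{{\mathrm{even}}}
\newcommand{\od}{{\mathrm{odd}}}
\DeclareMathOperator{\nilbd}{nil_{BD}}
\DeclareMathOperator{\nilbg}{nil_{BG}}
\DeclareMathOperator{\epfl}{epfl}
\DeclareMathOperator{\cocat}{cocat}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
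\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A Tits alternative for loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 55P35; Secondary 55P62, 17B01, 17B70, 13D07}
\keywords{loop space, homotopy nilpotent, group law, homotopy Lie algebra, depth, polynomial identity, Avramov--F\'elix conjecture}

\begin{document}

\begin{abstract}
Commutativity, nilpotency and solvability are group laws which a loop space may satisfy up to homotopy. We consider arbitrary laws and prove an alternative for simply connected finite complexes $Z$. Either $Z$ is rationally elliptic, and its rational loop space is nilpotent in the coherent sense of Biedermann and Dwyer, or $\Omega Z$ satisfies no law at all. The reason is algebraic: an infinite dimensional graded Lie algebra of finite depth satisfies no polynomial identity. It follows that the Avramov--F\'elix conjecture on free Lie subalgebras holds after completion, for spaces and for local rings of residue characteristic different from $2$.
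\end{abstract}

\maketitle

\section*{Introduction}

By Hubbuck's Torus Theorem \cite{Hubbuck}, a connected finite loop space which satisfies the commutative law up to homotopy is a torus. Costoya, Scherer and Viruel \cite[Theorem 3.6]{CSV} reach the same conclusion from nilpotency, provided it is understood in the coherent sense of Biedermann and Dwyer \cite{BD}. They also relate this notion to the classical one of Berstein and Ganea \cite{BG}, through Ganea's cocategory and the length of a tower of principal fibrations with infinite loop space fibers \cite[Theorem 1.5]{CSV}:
\begin{equation}\label{eq:chain}
\nilbg(\Omega Z)\leq \cocat(Z)\leq \epfl(Z)\leq \nilbd(\Omega Z).
\end{equation}
The invariant on the left only records that a group law holds up to homotopy. When $\Omega Z$ is finite this is a weak restriction, since Hopkins \cite{Hopkins} proved that $\nilbg(\Omega Z)$ is finite whenever the homology is torsion free.

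In this paper the finiteness condition is put on the classifying space $Z$, and we ask when $\Omega Z$ can satisfy \emph{any} law up to homotopy. A simply connected finite complex is rationally \emph{elliptic} if its homotopy Lie algebra $L_Z=\pi_*(\Omega Z)\otimes\Q$ is finite dimensional, and \emph{hyperbolic} otherwise. In the hyperbolic case $L_Z$ grows exponentially \cite{FHT82}, and two kinds of laws have been ruled out. F\'elix, Halperin, Jacobsson, Lemaire and Thomas \cite{FHJLT} proved that the solvable radical of $L_Z$ is finite dimensional, and F\'elix, Halperin and Thomas \cite{Engel} obtained a similar bound on the Engel elements.

Behind these results stands a conjecture of Avramov and F\'elix, \cite{Avramov} and \cite[Section 39]{FHT}. It predicts that the homotopy Lie algebra of a hyperbolic space, or of a local ring which is not a complete intersection, contains a free Lie algebra on two generators. This is a counterpart of the Tits alternative for linear groups \cite{Tits}. To our knowledge it has been established only in special cases, such as those in \cite{Avramov} and \cite{BJ}.

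We prove that the alternative holds for the loop space itself.

\medskip
\noindent{\bf Theorem~\ref{thm:tits}.}
{\it Let $Z$ be a simply connected space with finite Betti numbers and finite LS category, for instance a simply connected finite complex. Exactly one of the following holds.
\begin{enumerate}
\item $Z$ is rationally elliptic and $\nilbd(\Omega Z_\Q)$ is finite.
\item Neither $\Omega Z$ nor $\Omega Z_\Q$ satisfies a law up to homotopy. In particular the two projections generate a free group of rank two in $[\Omega Z\times\Omega Z,\Omega Z]$.
\end{enumerate}}
\medskip

Thus, for the rationalization of a finite complex, a single law holding up to homotopy forces all four invariants in \eqref{eq:chain} to be finite. There is also a mod $p$ statement at large primes, Theorem~\ref{thm:modp}.

The only property of $L_Z$ we need is that it has finite depth \cite{FHJLT}. The topological result is deduced from the following theorem, in which the ground field has any characteristic other than $2$.

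\medskip
\noindent{\bf Theorem~\ref{thm:lie}.}
{\it Let $L$ be an infinite dimensional, positively graded Lie algebra of finite type and finite depth. Then $L_\ev$ satisfies no polynomial identity, and its completion $\prod_i L_{2i}$ contains a dense free Lie subalgebra of infinite rank.}
\medskip

This gives the Avramov--F\'elix conjecture for the \emph{completed} homotopy Lie algebra, see Corollary~\ref{cor:AF}. It does not give the conjecture as originally stated, because our free generators are infinite sums of homogeneous elements.

The proof is a count. Let $n!\,\alpha_n$ be the number of linearly independent multilinear brackets in $n$ variables, with even values, seen as functions on the elements of high degree of $L$. If there is an identity, an argument of Grishkov \cite{Grishkov} and Razmyslov \cite{Razmyslov} shows that $\alpha_n$ decreases faster than any exponential. Finite depth, on the other hand, forces $L$ to act almost faithfully on a bounded number of its own tensor powers. We turn this into an inequality $\alpha_{n'}\geq \alpha_n^2/(Cn^2)$, with $n'$ close to $2n$, which is incompatible with such a decrease. The idea that depth controls the size of the adjoint action comes from \cite{FHJLT}, \cite{Engel} and \cite{polydepth}. The new step is the inequality, Proposition~\ref{prop:doubling}.

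\section{Background and first results}
\label{sec:background}

We fix the terminology and explain how a law in a loop space produces an identity in a Lie algebra.

\subsection{Laws up to homotopy}

\begin{definition}
Let $w$ be a non-trivial element of the free group $F_r$. A loop space $X$ \emph{satisfies the law $w$ up to homotopy} if the word map $w\colon X^r\to X$ is null-homotopic.
\end{definition}

Equivalently, all the groups $[W,X]$ satisfy $w$. For example $\nilbg(X)\leq n$ means that $X$ satisfies the commutator law of length $n+1$. Since $F_r$ embeds in $F_2$, we may always take $r=2$. Hence $X$ satisfies no law if and only if the two projections freely generate a subgroup of $[X\times X,X]$.

The coherent nilpotency of \cite{BD} will only appear through \eqref{eq:chain} and the next observation.

\begin{lemma}
\label{lem:postnikov}
Let $Y$ be a simply connected space with $\pi_iY=0$ for $i>n$. Then $\nilbd(\Omega Y)$ is finite.
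\end{lemma}

\begin{proof}
The identity functor is $1$-analytic, so that $Y\to P_m(\mathrm{id})(Y)$ is $(n+1)$-connected for large $m$, \cite[Theorem 1.13]{Goodwillie}. The target is the value at $S^0$ of the $m$-excisive functor $P_m(\mathrm{id})(Y\wedge -)$, and its loop space is therefore a homotopy nilpotent group \cite[Corollary 9.3]{BD}. Postnikov sections are simplicial functors which preserve products up to homotopy, so they preserve homotopy nilpotent groups. The $(n-1)$-st section of this loop space is $\Omega Y$.
\end{proof}

\subsection{Graded Lie algebras and depth}

Let $\kk$ be a field of characteristic different from $2$. Graded Lie algebras are concentrated in positive degrees, are finite dimensional in each degree, and obey the usual sign rule. In characteristic $3$ we include the axiom $[x,[x,x]]=0$. We write $L_{\geq K}$ for the ideal of elements of degree at least $K$.

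The enveloping algebra $UL$ acts on every ideal of $L$ by the adjoint action, and diagonally on its tensor powers. The associated graded algebra of $UL$ for the Poincar\'e--Birkhoff--Witt filtration is $\Sym(L)$, which is polynomial on $L_\ev$ and exterior on $L_\od$. The leading term in $\Sym(L)$ of a non-zero element of $UL$ is called its \emph{symbol}.

The \emph{depth} of a connected graded algebra $A$ is the least $e$ such that $\Ext^e_A(\kk,A)\neq0$, and $\depth L=\depth UL$. If $M$ is a right $A$-module with graded dual $M^\vee$, then
\begin{equation}\label{eq:dual}
\Ext^e_A(\kk,M^\vee)\cong \Tor_e^A(M,\kk)^\vee .
\end{equation}
We will use the following results.

\begin{theorem}
\label{thm:known}
Let $Z$ be a simply connected space.
\begin{enumerate}
\item If $H_*(Z;\kk)$ has finite type, then $\depth H_*(\Omega Z;\kk)\leq\cat Z$, \cite{FHJLT,FHLT}.
\item The Hopf algebra $H_*(\Omega Z;\Q)$ is isomorphic to $UL_Z$, \cite{MM}.
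\item If $Z$ is a finite complex and $p>\dim Z$ is an odd prime, then the Hopf algebra $H_*(\Omega Z;\F_p)$ is the enveloping algebra of a graded Lie algebra, \cite{Halperin}.
\end{enumerate}
\end{theorem}

The next lemma is contained in \cite{FHJLT}. We include the short proof.

\begin{lemma}
\label{lem:ideals}
Let $J$ be an ideal in a graded Lie algebra $L$ of finite depth. Then $J$ has finite depth. If $J$ is concentrated in odd degrees, it is finite dimensional.
\end{lemma}

\begin{proof}
As a graded $UJ$-module, $UL$ is free on a basis of finite type, hence a product of shifted copies of $UJ$. If $\Ext^*_{UJ}(\kk,UJ)$ were zero, then $\Ext^*_{UJ}(\kk,UL)$ would be zero, and so would $\Ext^*_{UL}(\kk,UL)$ by the Hochschild--Serre spectral sequence.

Suppose that $J$ is odd, with an infinite basis $x_1,x_2,\dots$. Then $UJ=\Lambda$ is an exterior algebra, and $\Lambda^\vee$ is the union of the duals $\Lambda_n^\vee$ of the quotients $\Lambda(x_1,\dots,x_n)$. The inclusion of $\kk$ as the socle of the free module $\Lambda(x)^\vee$ induces zero on $\Tor^{\Lambda(x)}(-,\kk)$. By the K\"unneth formula, $\Lambda_n^\vee\subset\Lambda_{n+1}^\vee$ induces zero on $\Tor^\Lambda(-,\kk)$. Hence $\Tor^\Lambda(\Lambda^\vee,\kk)=0$, and by \eqref{eq:dual} the depth of $J$ is infinite, a contradiction.
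\end{proof}

\subsection{From laws to identities}

\begin{definition}
\label{def:identity}
An \emph{even identity} of $L$ is a non-zero multilinear polynomial $\varphi$ in $m\geq1$ non-commuting variables such that $\varphi(\ad x_1,\dots,\ad x_m)=0$ on $L$, for all homogeneous $x_1,\dots,x_m\in L_\ev$.
\end{definition}

If the ordinary Lie algebra $L_\ev$ satisfies a polynomial identity, then it satisfies a multilinear one, by linearization. The latter, written as an associative polynomial, is an even identity of $L$. Group laws also lead to even identities, by the classical method of Magnus \cite[Chapter 5]{MKS}.

\begin{proposition}
\label{prop:magnus}
Let $X$ be a connected loop space such that $H_*(X;\kk)\cong UL$ as Hopf algebras. If $X$ satisfies a law up to homotopy, then $L$ has an even identity.
\end{proposition}

\begin{proof}
Let $w\in F_2$ be the law. The Magnus homomorphism from $F_2$ to the units of $\kk\langle\!\langle A,B\rangle\!\rangle$ is injective, so that
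\[
w(1+A,1+B)=1+w_m(A,B)+\text{terms of degree}>m
\]
with $w_m$ non-zero and homogeneous of degree $m\geq 1$. Choose a monomial occurring in $w_m$ and let $a$ be its degree in $A$.

Put $R=\kk[t_1,\dots,t_m]/(t_1^2,\dots,t_m^2)$. Given $x_1,\dots,x_m\in L_\ev$, the elements
\[
g=\prod_{i\leq a}(1+t_ix_i),\qquad h=\prod_{i>a}(1+t_ix_i)
\]
of $U(L_\ev)\otimes R$ are group-like. The word map induces a map $w_*\colon UL\otimes UL\to UL$ built from the coproduct, the antipode and the product, so that $w_*(g\otimes h)=w(g,h)$. As the word map is null-homotopic, $w(g,h)=1$.

The coefficient of $t_1\cdots t_m$ in $w(g,h)$ is the same as in $w_m(\sum_{i\leq a}t_ix_i,\sum_{i>a}t_ix_i)$. It is a multilinear polynomial $\varphi(x_1,\dots,x_m)$. The coefficient in $\varphi$ of a word in the $x_i$ is the coefficient in $w_m$ of the corresponding word in $A$ and $B$, hence $\varphi\neq0$. We have shown that $\varphi(x_1,\dots,x_m)=0$ in $UL$, so it acts as zero on $L$.
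\end{proof}

\section{Finite depth and the growth of multilinear brackets}
\label{sec:growth}

Throughout this section $L$ is an infinite dimensional graded Lie algebra, and $d\geq1$ is an integer with $\depth L\leq d$. We bound the number of independent multilinear brackets on $L$ from below, and then from above in the presence of an identity.

\subsection{The adjoint action on tensor powers}

Fix a homogeneous basis of $L$, whose elements we call variables.

\begin{lemma}
\label{lem:regular}
Let $Q$ be a finite dimensional graded Lie algebra. Let $u_0,\dots,u_d$ be homogeneous elements of $U(Q_\ev)$ whose symbols form a regular sequence in $\Sym(Q_\ev)$. If a countably generated graded $UQ$-module $M$ is annihilated by every $u_i$, then $\Ext^a_{UQ}(M,UQ)=0$ for $a\leq d$.
\end{lemma}

\begin{proof}
Suppose first that $M$ is finitely generated, and filter it by applying the Poincar\'e--Birkhoff--Witt filtration to a finite set of generators. The symbols of the $u_i$ annihilate $\gr M$. They form a central regular sequence of length $d+1$ in $\Sym(Q)$, since this algebra is free over $\Sym(Q_\ev)$. By Rees' lemma,
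\[
\Ext^a_{\Sym(Q)}(\gr M,\Sym(Q))=0\quad\text{for } a\leq d .
\]
As $\Sym(Q)$ is Noetherian, $M$ has a resolution $P_*$ by finitely generated filtered free modules such that $\gr P_*$ resolves $\gr M$. The filtration on each $\Hom_{UQ}(P_a,UQ)$ is exhaustive and bounded below, and the associated graded complex is $\Hom_{\Sym(Q)}(\gr P_*,\Sym(Q))$. The latter is exact in degrees $\leq d$, hence so is $\Hom_{UQ}(P_*,UQ)$.

In general $M$ is the union of an increasing sequence of finitely generated submodules, and we conclude by the Milnor exact sequence.
\end{proof}

\begin{proposition}
\label{prop:faithful}
Let $u_0,\dots,u_d$ be homogeneous elements of $U(L_\ev)$ whose symbols are non-constant polynomials in pairwise disjoint sets of variables. Then, for all large $K$, some $u_i$ acts non-trivially on $(L_{\geq K})^{\otimes c}$ for some $1\leq c\leq d$.
\end{proposition}

\begin{proof}
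Let $e=\depth L$, $N=L_{\geq K}$ and $Q=L/N$. The module $(UL)^\vee$ is the increasing union of the modules $(UQ)^\vee$, and $\Tor$ commutes with such unions. By \eqref{eq:dual}, a non-zero class in $\Tor_e^{UL}((UL)^\vee,\kk)$ exists and shows that
\begin{equation}\label{eq:nonzero}
\Ext^e_{UL}(\kk,UQ)\neq0
\end{equation}
for all large $K$. We take $K$ also larger than the degrees of the $u_i$. Their images in $UQ$ then have the same symbols. Being non-constant homogeneous polynomials in disjoint sets of variables, these symbols form a regular sequence.

Consider the change of rings spectral sequence
\[
\Ext^a_{UQ}(H_c(N),UQ)\Longrightarrow \Ext^{a+c}_{UL}(\kk,UQ),
\]
where $H_c(N)=\Tor_c^{UL}(UQ,\kk)=\Tor_c^{UN}(\kk,\kk)$. This is the homology of the Chevalley--Eilenberg complex of $N$, and the module structure is induced by the adjoint action of $L$. The $c$-th term of that complex consists of the graded symmetric tensors of length $c$ on the suspension of $N$. Therefore, up to a shift of degrees, the $U(L_\ev)$-module $H_c(N)$ is a subquotient of $N^{\otimes c}$.

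The $u_i$ annihilate $H_0(N)=\kk$ since they have positive degree. If they also annihilated $N^{\otimes c}$ for $1\leq c\leq d$, then Lemma~\ref{lem:regular} would show that the spectral sequence vanishes in total degrees $\leq d$. This contradicts \eqref{eq:nonzero}.
\end{proof}

\subsection{Brackets at infinity}

Let $S$ be a finite non-empty set. For each choice of parities $\chi\colon S\to\Z/2$, consider the free graded associative algebra on letters $x_i$, $i\in S$, of parity $\chi(i)$. Let $T_\chi(S)$ be the span of the words in which every letter occurs exactly once, and $\Lie_\chi(S)\subset T_\chi(S)$ the span of the iterated graded commutators. We write $T^+(S)$ and $\Lie^+(S)$ for the direct sums over all $\chi$ of even total parity, and $\Lie^-(S)$ for the direct sum over all $\chi$ of odd total parity.

A \emph{tuple} is a family $a=(a_i)_{i\in S}$ of homogeneous elements of $L$. If $\varphi$ belongs to one of these direct sums, we obtain $\varphi(a)\in UL$ by substituting $a$ in the component of $\varphi$ whose parities are those of $a$.

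\begin{definition}
\label{def:infinity}
Let $V^\pm(S)$ be the quotient of $\Lie^\pm(S)$ by the subspace of those $f$ which vanish on all tuples in $L_{\geq K}$, for some $K$. Let $A(S)$ be the quotient of $T^+(S)$ by the subspace of those $\varphi$ such that, for some $K$, the element $\varphi(a)$ annihilates $L_{\geq K}$ for all tuples $a$ in $L_{\geq K}$. We write $V^\pm(n)$ and $A(n)$ when $S=\{1,\dots,n\}$, and set
\[
\alpha_n=\frac{\dim V^+(n)}{n!},\qquad \beta_n=\frac{\dim A(n)}{n!}.
\]
\end{definition}

\begin{lemma}
\label{lem:parity}
For all $n\geq1$ we have
\[
\dim A(n)\leq \dim V^+(n+1)+\dim V^-(n+1),\qquad \dim V^-(n)\leq\dim V^+(n+1).
\]
Moreover $L_\ev$ is infinite dimensional, so that $\alpha_1=1$.
\end{lemma}

\begin{proof}
Send $\varphi$ to the pair of brackets $\varphi(\ad x_1,\dots,\ad x_n)x_{n+1}$, with $x_{n+1}$ even in the first and odd in the second. By definition this embeds $A(n)$ in $V^+(n+1)\oplus V^-(n+1)$.

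For the second inequality, send $f\in\Lie^-(n)$ to $[f,x_{n+1}]$ with $x_{n+1}$ odd. Suppose that this bracket vanishes on $N=L_{\geq K}$. Then the values of $f$ on $N$ belong to
\[
J=\{v\in N_\od : [v,N_\od]=0\}.
\]
By the Jacobi identity $J$ is an ideal of $N$. Lemma~\ref{lem:ideals}, applied first to $N\subset L$ and then to $J\subset N$, shows that $J$ is finite dimensional. For degree reasons $f$ vanishes on $L_{\geq K'}$ when $K'$ is large. Thus we have an embedding $V^-(n)\to V^+(n+1)$.

If $L_\ev$ were finite dimensional, we would have $V^+(2)=0$, hence $V^-(1)=0$, and $L$ would be finite dimensional.
\end{proof}

We now multiply brackets on disjoint sets of letters. Fix $n\geq1$, put $t=d+1$, and let $S$ have $tn$ elements. For each subset $B\subset S$ with $n$ elements choose a subspace $E(B)\subset\Lie^+(B)$ mapping isomorphically onto $V^+(B)$. For each partition $\pi$ of $S$ into $t$ blocks of size $n$ choose a numbering $B_1,\dots,B_t$ of the blocks, and set
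\[
E=\bigoplus_\pi E(B_1)\otimes\dots\otimes E(B_t).
\]
There are $(tn)!/(t!\,(n!)^t)$ such partitions, so that
\begin{equation}\label{eq:dimE}
\dim E=(tn)!\,\alpha_n^t/t! .
\end{equation}
Multiplication defines a linear map $\mu\colon E\to T^+(S)$.

\begin{lemma}
\label{lem:symbol}
Let $e\in E$ be non-zero. For every $K$ there is a tuple $a$ in $L_{\geq K}$ such that $\mu(e)(a)\in U(L_\ev)$ has a non-zero symbol in $\Sym^t(L_\ev)$.
\end{lemma}

\begin{proof}
Choose $\pi=\{B_1,\dots,B_t\}$ such that the component $e_\pi$ is non-zero. For any $K'$, the evaluations $E(B_j)\to L$ at tuples in $L_{\geq K'}$ are jointly injective. We can therefore evaluate the tensor factors of $e_\pi$ one after the other, at elements of arbitrarily high degree, without ever obtaining zero. We do so in $L_{\geq K}$, in such a way that
\[
|a_i|>D_1+\dots+D_{j-1}\quad\text{for all } i\in B_j,\qquad\text{where } D_j=\sum_{i\in B_j}|a_i| .
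\]
The result is a non-zero element of $L_{D_1}\otimes\dots\otimes L_{D_t}$. As the $D_j$ are distinct, this tensor product is a direct summand of $\Sym^t(L_\ev)$, in the decomposition by the degrees of the $t$ factors.

The element $\mu(e)(a)$ has filtration at most $t$, and its class in $\Sym^t(L_\ev)$ is the sum of the contributions of all partitions. Suppose that $\pi'$ contributes to the above summand. Then its blocks have total degrees $D_1,\dots,D_t$. The block of total degree $D_j$ contains no element of $B_{j+1}\cup\dots\cup B_t$. All blocks have $n$ elements, so by induction on $j$ this block is $B_j$. Hence $\pi'=\pi$, and the contribution of $\pi$ is not cancelled.
\end{proof}

\begin{lemma}
\label{lem:injective}
Let $e\in E$. Suppose that, for some $K$, the element $\mu(e)(a)$ annihilates $(L_{\geq K})^{\otimes c}$ for all tuples $a$ in $L_{\geq K}$ and all $1\leq c\leq d$. Then $e=0$.
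\end{lemma}

\begin{proof}
Otherwise apply Lemma~\ref{lem:symbol} $d+1$ times, starting in $L_{\geq K}$ and choosing each tuple in degrees higher than the total degree of the previous one. We obtain homogeneous elements $u_0,\dots,u_d$ whose symbols are non-constant and involve variables from disjoint ranges of degrees. They annihilate $(L_{\geq K'})^{\otimes c}$ for all $K'\geq K$ and $1\leq c\leq d$, which contradicts Proposition~\ref{prop:faithful}.
\end{proof}

When $d+1$ brackets act on at most $d$ tensor factors, two of them act on the same factor. This gives the main estimate.

\begin{proposition}
\label{prop:doubling}
Let $C=24\,(d+1)!\,d^{d+2}$. For every $n\geq1$ there is $n'\in\{2n+1,2n+2\}$ such that
\[
\alpha_{n'}\geq\frac{\alpha_n^2}{Cn^2}.
\]
\end{proposition}

\begin{proof}
We may assume that $\alpha_n>0$. Consider the functions which assign to each tuple $(a_i)_{i\in S}$ in $L_{\geq K}$ a linear map $(L_{\geq K})^{\otimes c}\to L^{\otimes c}$. Let $G_c$ be the direct limit of these vector spaces of functions as $K$ increases. Letting $\mu(e)(a)$ act defines a linear map
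\[
\rho\colon E\longrightarrow G_1\oplus\dots\oplus G_d,
\]
which is injective by Lemma~\ref{lem:injective}. We bound the dimension of its image.

Let $f_j\in E(B_j)$ for $1\leq j\leq t$. The values $f_j(a)$ are primitive and of even degree, so their product acts on a $c$-fold tensor product as
\[
\sum_{\kappa}\ \bigotimes_{l=1}^c\ \prod_{j\in\kappa^{-1}(l)}\ad f_j(a).
\]
Here $\kappa$ runs over the maps $\{1,\dots,t\}\to\{1,\dots,c\}$, and the products are taken in increasing order of $j$.

Fix $c$ and $\kappa$. Since $t>c$, we can also fix two indices $j<j'$ which are consecutive in a fiber of $\kappa$. In $G_c$, the term indexed by $\kappa$ depends only on the class of $f_jf_{j'}$ in $A(B_j\cup B_{j'})$ and on the classes of the remaining $f_i$ in $V^+(B_i)$, and it depends on these classes multilinearly. As the partition and the $f_i$ vary, these terms therefore stay in the image of a single linear map defined on
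\[
\bigoplus A(D)\otimes V^+(B'_1)\otimes\dots\otimes V^+(B'_{t-2}).
\]
The sum is taken over the ordered decompositions $S=D\sqcup B'_1\sqcup\dots\sqcup B'_{t-2}$ with $|D|=2n$ and $|B'_i|=n$, so its dimension is $(tn)!\,\beta_{2n}\alpha_n^{t-2}$.

There are at most $d^{t+1}$ pairs $(c,\kappa)$. By \eqref{eq:dimE} and the injectivity of $\rho$,
\[
\frac{\alpha_n^t}{t!}\leq d^{t+1}\beta_{2n}\,\alpha_n^{t-2},\qquad\text{that is,}\qquad \beta_{2n}\geq\frac{\alpha_n^2}{t!\,d^{t+1}} .
\]
Lemma~\ref{lem:parity} gives $\dim A(2n)\leq\dim V^+(2n+1)+\dim V^+(2n+2)$. For one of the two values of $n'$ we conclude that
\[
\alpha_{n'}\geq\frac{\beta_{2n}}{2(2n+1)(2n+2)}\geq\frac{\beta_{2n}}{24n^2}\geq\frac{\alpha_n^2}{Cn^2}. \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:lower}
We have $\limsup_n\alpha_n^{1/n}>0$.
\end{corollary}

\begin{proof}
Start from $n_0=1$, where $\alpha_1=1$, and let $n_{j+1}=n_j'$. Then $2^j\leq n_j\leq4^j$, and the numbers $\gamma_j=2^{-j}\log\alpha_{n_j}$ satisfy
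\[
\gamma_{j+1}\geq\gamma_j-2^{-j-1}(\log C+2j\log4).
\]
The subtracted terms form a convergent series, with sum $\lambda>0$ say. Hence $\alpha_{n_j}\geq \exp(-\lambda2^j)\geq \exp(-\lambda n_j)$ for all $j$.
\end{proof}

\subsection{The effect of an identity}

For ordinary Lie algebras the next proposition is due to Grishkov \cite{Grishkov} and Razmyslov \cite{Razmyslov}. We follow Razmyslov's argument. Since our identity is only assumed for even elements, we add a pigeonhole step of a kind which is familiar in the theory of graded identities.

All words below have pairwise distinct letters, taken from a totally ordered set. A non-empty word is \emph{special} if its first letter is its largest one. An \emph{$m$-chain} in a word is a factor $w_1\cdots w_m$, where the $w_i$ are special words whose first letters decrease. Let $r_n(m)$ be the number of orderings of $n$ letters which contain no $m$-chain.

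\begin{lemma}
\label{lem:entire}
For each $m\geq1$ the series $R_m(z)=\sum_n r_n(m)z^n/n!$ has infinite radius of convergence.
\end{lemma}

\begin{proof}
We have $R_1=1$. Let $m\geq2$, and write a non-empty word without $m$-chain as $uxv$, where $x$ is the largest letter. Then $u$ has no $m$-chain. Moreover $v$ has no $(m-1)$-chain, for if $v=v'w_2\cdots w_mv''$, then $(xv')w_2\cdots w_m$ would be an $m$-chain. Thus $R_m'\leq R_mR_{m-1}$ coefficientwise. Since $R_m(0)=1$, the coefficients of $R_m$ are bounded by those of $\exp\int_0^zR_{m-1}$, which is entire by induction.
\end{proof}

\begin{proposition}
\label{prop:upper}
If $L$ has an even identity, then $\lim_n\alpha_n^{1/n}=0$.
\end{proposition}

\begin{proof}
After renumbering the variables and rescaling, the identity has the form
\[
\varphi=z_1\cdots z_m+\sum_{\sigma\neq1}c_\sigma z_{\sigma(1)}\cdots z_{\sigma(m)} .
\]
Fix parities for $x_1<\dots<x_n$. We claim that, modulo polynomials all of whose values annihilate $L$, every ordering of these letters is a linear combination of orderings without $2m$-chain.

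Consider a word containing a $2m$-chain. Among the $2m+1$ initial products of the special words in the chain, the empty one included, $m+1$ have the same parity. Cutting at these places, we write our word as $uw_1\cdots w_mv$, where $w_1\cdots w_m$ is an $m$-chain and every $w_i$ is even.

Let $[w_i]$ be the left-normed graded commutator on the letters of $w_i$. It equals $w_i$ plus a combination of words starting with a smaller letter. The values of $[w_i]$ are even elements of $L$, so the values of
\[
u\,\varphi([w_1],\dots,[w_m])\,v
\]
annihilate $L$. This polynomial is our word plus a combination of lexicographically smaller words. Indeed, this is clear for the term $u[w_1]\cdots[w_m]v$. For $\sigma\neq1$, let $i$ be the first index it moves. Then $\sigma(i)>i$, and all letters of $w_{\sigma(i)}$ are smaller than the first letter of $w_i$. The claim follows by induction on the lexicographic order.

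By the Jacobi identity, the multilinear brackets in $x_1,\dots,x_{n+1}$ are spanned by the elements $\ad x_{\sigma(1)}\cdots\ad x_{\sigma(n)}(x_{n+1})$. There are $2^n$ choices of parities with even total, so the claim gives
\[
\dim V^+(n+1)\leq2^n\,r_n(2m).
\]
We conclude by Lemma~\ref{lem:entire}.
\end{proof}

\section{The alternative for Lie algebras and for loop spaces}
\label{sec:main}

The two estimates of the previous section are incompatible. We first draw the algebraic conclusion. For the passage to free subalgebras we use a Baire category argument, as Epstein did for Lie groups \cite{Epstein}.

\begin{theorem}
\label{thm:lie}
Let $L$ be an infinite dimensional, positively graded Lie algebra of finite type and finite depth. Then $L$ has no even identity. In particular $L_\ev$ satisfies no polynomial identity. Moreover its completion $\widehat L=\prod_iL_{2i}$ contains a dense free Lie subalgebra of infinite rank.
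\end{theorem}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:lower} and Proposition~\ref{prop:upper}. By Lemma~\ref{lem:ideals} it also applies to each ideal $L_{\geq K}$.

The ideals $\widehat L_{\geq K}$ define a complete metrizable topology on the ordinary Lie algebra $\widehat L$. We show that a non-zero Lie polynomial $f$ in $n$ variables cannot vanish on an open set $a+(\widehat L_{\geq K})^n$. Let $m$ be the total degree of $f$, and choose a non-zero component of multidegree $(m_1,\dots,m_n)$ with $\sum m_i=m$. Take $m$ successive differences of $f$ at $a$, of which $m_i$ are in the $i$-th variable, with even increments $h_1,\dots,h_m\in L_{\geq K}$. The result is $\varphi(h_1,\dots,h_m)$, where $\varphi$ is the full linearization of the chosen component. In any characteristic $\varphi$ is non-zero as an associative polynomial. If $f$ vanished on the open set, $\varphi$ would be an even identity of $L_{\geq K}$.

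By Lemma~\ref{lem:parity}, $L_\ev$ has an infinite homogeneous basis $e_1,e_2,\dots$. Consider the completely metrizable space
\[
P=\prod_{i\geq1}\big(e_i+\widehat L_{>|e_i|}\big).
\]
The entries of any $a\in P$ span a dense subspace of $\widehat L$. Let $\mathcal F_n$ be the finite dimensional space of Lie polynomials of degree at most $n$ in the first $n$ variables, and let $N_n(a)\subset\mathcal F_n$ be the kernel of the evaluation at $a$. For large $K$ it is also the kernel of the evaluation modulo $\widehat L_{\geq K}$. Hence $N_n(a')\subset N_n(a)$ for all $a'$ close to $a$, and the set $P_n=\{a:N_n(a)=0\}$ is open.

If $N_n(a)\neq0$, the previous paragraphs provide points $a'$, arbitrarily close to $a$, for which this inclusion is strict. Repeating this at most $\dim\mathcal F_n$ times, we see that $P_n$ is dense. By Baire's theorem there is a point in all the $P_n$, and its entries freely generate a dense Lie subalgebra.
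\end{proof}

Recall that a Noetherian local ring $R$ with residue field $\kk$ has a homotopy Lie algebra $\pi^*(R)$, whose enveloping algebra is $\Ext_R^*(\kk,\kk)$.

\begin{corollary}
\label{cor:AF}
Each of the following Lie algebras contains a dense free Lie subalgebra of infinite rank:
\begin{enumerate}
\item $\prod_i\big(\pi_{2i}(\Omega Z)\otimes\Q\big)$, where $Z$ is simply connected and rationally hyperbolic, with finite Betti numbers and finite LS category;
\item $\prod_i\pi^{2i}(R)$, where $R$ is a Noetherian local ring, of residue characteristic different from $2$, which is not a complete intersection.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $L_Z$ has finite depth by Theorem~\ref{thm:known}. In the second case $\pi^*(R)$ has finite depth by \cite{FHJLT}, and it is infinite dimensional by Gulliksen's theorem \cite{Gulliksen}.
\end{proof}

Theorem~\ref{thm:lie} is not a formal consequence of the three properties of hyperbolic spaces recalled in the introduction.

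\begin{example}
Let $I$ be the augmentation ideal of a polynomial algebra over $\Q$ with $2^i$ generators in degree $2i$ for each $i\geq1$, and let $L=\mathfrak{so}_3(\Q)\otimes I$. This Lie algebra grows exponentially. It has no non-zero solvable ideal, because it spans a simple Lie algebra over the field of fractions. No non-zero element acts locally nilpotently, because a sum of three squares of rational polynomials vanishes only if each of them does. However, $L$ satisfies every identity of $\mathfrak{so}_3$.
\end{example}

We turn to loop spaces, and begin with the mod $p$ statement.

\begin{theorem}
\label{thm:modp}
Let $Z$ be a simply connected finite complex and $p>\dim Z$ an odd prime. If $\Omega Z_{(p)}$ satisfies a law up to homotopy, then $H_*(\Omega Z;\F_p)$ is the enveloping algebra of a finite dimensional Lie algebra. In particular it has polynomial growth.
\end{theorem}

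\begin{proof}
By Theorem~\ref{thm:known} we have $H_*(\Omega Z_{(p)};\F_p)\cong H_*(\Omega Z;\F_p)\cong UL$, where $L$ has finite depth. Proposition~\ref{prop:magnus} provides an even identity, so $L$ is finite dimensional by Theorem~\ref{thm:lie}.
\end{proof}

We finally prove the alternative announced in the title.

\begin{theorem}
\label{thm:tits}
Let $Z$ be a simply connected space with finite Betti numbers and finite LS category. Exactly one of the following holds.
\begin{enumerate}
\item $Z$ is rationally elliptic and $\nilbd(\Omega Z_\Q)$ is finite.
\item Neither $\Omega Z$ nor $\Omega Z_\Q$ satisfies a law up to homotopy. In particular the two projections generate a free group of rank two in $[\Omega Z\times\Omega Z,\Omega Z]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The two cases exclude each other, because by \eqref{eq:chain} the first one implies that $\Omega Z_\Q$ satisfies a commutator law. If $L_Z$ is finite dimensional, then Lemma~\ref{lem:postnikov} applied to $Z_\Q$ gives (1).

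Suppose that $L_Z$ is infinite dimensional. By Theorem~\ref{thm:known} it has finite depth, and $UL_Z$ is the rational homology of both $\Omega Z$ and $\Omega Z_\Q$. Theorem~\ref{thm:lie} shows that $L_Z$ has no even identity, and Proposition~\ref{prop:magnus} gives (2).
\end{proof}

Combining this with \eqref{eq:chain}, we obtain the following.

\begin{corollary}
Let $Z$ be as in Theorem~\ref{thm:tits}. Then $\Omega Z_\Q$ satisfies a law up to homotopy if and only if one of the invariants $\nilbg(\Omega Z_\Q)$, $\cocat(Z_\Q)$, $\epfl(Z_\Q)$ and $\nilbd(\Omega Z_\Q)$ is finite. In that case all of them are finite and $Z$ is rationally elliptic. \hfill$\square$
\end{corollary}

The assumption on the category cannot be removed: $BU$ has infinitely many non-trivial rational homotopy groups and a homotopy commutative loop space. We do not know whether the assumption on $p$ can be removed from the growth statement in Theorem~\ref{thm:modp}. At small primes the loop space homology need not be an enveloping algebra, and the regular sequences used in Proposition~\ref{prop:faithful} are no longer available.

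\end{document}
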